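\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\D}{\mathrm{D}^b}
\newcommand{\sym}{\mathrm{Sym}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\ca}{\mathcal{A}}
\newcommand{\cb}{\mathcal{B}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\cn}{\mathcal{N}}
\newcommand{\ct}{\mathcal{T}}
\newcommand{\cw}{\mathcal{W}}
\newcommand{\cy}{\mathcal{Y}}
\newcommand{\cp}{\mathcal{P}}

\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem*{cor*}{Corollary}
\newtheorem{rmk}{Remark}
\newtheorem{conj}{Conjecture}

\begin{document}

\title{Stable semiorthogonal decomposition of $\mathrm{D}^b(Bun_r^{L,s})$}
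\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a stable form of the BGMN conjecture in every rank and coprime degree. After finitely many products of symmetric powers and Jacobians are glued to the derived category of the moduli space of stable bundles on a curve, it has a full semiorthogonal decomposition into such products. The proof completes each wall crossing of stable pairs to a $\G_m$-equivariant flop and compares fixed loci.
\end{abstract}

\section{Introduction}

Let $X$ be a smooth projective complex curve of genus $g\geq 2$ with Jacobian $J$, and let $L$ be a line bundle of degree prime to $r$. The coarse moduli space $Bun_r^{L,s}$ of stable bundles of rank $r$ and determinant $L$ is a smooth Fano variety, and its derived category is expected to be assembled entirely from the curve. For $r=2$ this is the conjecture of Belmans, Galkin, Mukhopadhyay and Narasimhan (BGMN), which is now a theorem. For general $r$, Xu and Yau \cite[Conjecture 1]{XY} proposed blocks which are products of $r-1$ symmetric powers of $X$.

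A symmetric power of degree at least $g$ breaks further into copies of $J$ and a smaller symmetric power. We therefore call a variety \emph{standard} if it is a product of $r-1$ factors, each equal to $J$ or to $\sym^nX$ with $0\leq n\leq g-1$. A smooth proper dg category is \emph{standard} if it has a finite semiorthogonal decomposition into derived categories of standard varieties. The conjecture of Xu and Yau would imply that $\D(Bun_r^{L,s})$ is standard. For $r\geq 3$ the literature provides many blocks, but no description of their orthogonal complement.

Our result accounts for the whole category, at the price of a stabilization.

\begin{thm*}
For every $r\geq 2$ and every $L$ of degree prime to $r$, there is a smooth proper dg category $\cc$ with two full semiorthogonal decompositions
\begin{equation}\label{main}
\cc=\langle \D(Bun_r^{L,s}),\D(S_1),\dots,\D(S_a)\rangle=\langle \D(T_1),\dots,\D(T_b)\rangle,
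\end{equation}
where all $S_i$ and $T_j$ are standard varieties.
\end{thm*}

Neither decomposition has a residual component, not even a phantom. We do not prove that one can take $a=0$, so this falls short of the conjecture itself. For a very general curve, the difference between the two lists of blocks is determined by cohomology (Remark \ref{mult}).

\begin{cor*}
The class of $\D(Bun_r^{L,s})$ in the Grothendieck ring of smooth proper dg categories \cite{BLL} is an integer polynomial of degree at most $r-1$ in the classes of $\D(X),\D(\sym^2X),\dots,\D(\sym^{g-1}X)$ and $\D(J)$.
\end{cor*}

The proof starts from Thaddeus's idea \cite{Th1} of connecting a projective bundle over the moduli space to the empty set by varying the stability of pairs. In higher rank there are two difficulties.

The first is that the walls have nonabelian stabilizers, and their centers involve singular moduli spaces of semistable bundles. At a wall for pairs of rank $\rho$ we add $2\rho-2$ auxiliary sections and one auxiliary cosection. This turns the wall crossing into a flop, and the two sides are derived equivalent, equivariantly for a $\G_m$ rescaling the auxiliary data. On both sides the fixed loci are products of \emph{smooth} moduli spaces of pairs, so an induction closes.

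The second is that pairs give information about several copies of $\D(Bun_r^{L,s})$ at once. We show that the relevant categories form a group modulo stabilization, and then use two coprime numbers of copies.

We recall some earlier work. The rank two conjecture is stated in \cite{BGM}. Its blocks were constructed by Tevelev and Torres \cite{TT} and by Xu and Yau \cite{XY}. Tevelev \cite{Tev} proved that they generate, and Sink and Tevelev \cite{ST} treated even degree. G\'omez and Lee \cite{GL} decomposed the motivic Poincar\'e polynomial in rank three, and proposed products of symmetric powers and Jacobians as the pieces of the motive in general. Partial decompositions in higher rank are due to Belmans and Mukhopadhyay \cite{BM}, Lee and Moon \cite{LM} and Xu \cite{Xu}. Wall crossing for pairs of any rank was studied geometrically in \cite{BDW} and motivically in \cite{MR}. We use the window theorems of \cite{HL,BFK,HLS}. Studying an asymmetric wall through the windows of a symmetric representation is an idea from the work of P\u{a}durariu and Toda \cite{PT}, and the gluing formalism is that of \cite{Orl}.

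\section{The main theorem}

Fix $r\geq2$ and a point $x\in X$. In the first lemma, a \emph{category} is a smooth, proper, idempotent complete, pretriangulated dg category over $\mathbb{C}$. Semiorthogonal components of such categories, and their gluings along perfect bimodules, are again of this kind \cite{Orl}. Components are admissible, so mutations move them to any position. We write $\cc/\ca$ for the complement of a component $\ca\subset\cc$. The zero category counts as standard.

For $n\geq g$, the category $\D(\sym^nX)$ has a semiorthogonal decomposition into $n-g+1$ copies of $\D(J)$ and one copy of $\D(\sym^{2g-2-n}X)$, the latter being zero for $n>2g-2$ \cite{Toda}. Decompositions of the factors induce one of a product \cite{Kuz1}. Hence the derived category of any product of $r-1$ symmetric powers is standard.

Call a category \emph{substandard} if it is a component of a standard category. Call it \emph{stably standard} if it is a component of a standard category with standard complement. The main theorem says that $\D(Bun_r^{L,s})$ is stably standard.

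\begin{lem}\label{group}
\begin{enumerate}
\item A category $\cc=\langle\ca,\cb\rangle$ is substandard if and only if $\ca$ and $\cb$ are.
\item There are an abelian group $K$ and a class $[\ca]\in K$ for each substandard $\ca$, additive in semiorthogonal decompositions, such that $[\ca]=0$ if and only if $\ca$ is stably standard.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\ca\preceq\cc$ if $\ca$ is equivalent to a component of $\cc$ with standard complement. This relation is transitive.

Given $\cc_1=\langle\ca,\cb_1\rangle$ and $\cc_2=\langle\ca,\cb_2\rangle$, glue $\ca$ to $\cb_1\times\cb_2$ along the sum of the two bimodules. The resulting \emph{amalgam} contains $\cc_1$ with complement $\cb_2$, and $\cc_2$ with complement $\cb_1$. So having a common upper bound for $\preceq$ is an equivalence relation $\sim$. It is compatible with direct products, and $\ca\sim0$ means exactly that $\ca$ is stably standard.

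Being substandard is invariant under $\sim$. Indeed, suppose $\ca\preceq\cc$. If $\cc$ is substandard, then so is $\ca$. If $\ca$ is a component of a standard $\cn$, then the amalgam of $\cc$ and $\cn$ is standard and contains $\cc$.

We claim that
\begin{equation}\label{split}
\cc=\langle\ca,\cb\rangle\sim\ca\times\cb\quad\text{whenever $\ca$ is substandard.}
\end{equation}
Choose an embedding $i:\ca\to\cn$ with $\cn$ standard. Let $\phi:\cb\to\ca$ be the gluing functor, so that $\Hom_\cc(a,b)=\Hom_\ca(a,\phi b)$. Choose models in which $i$ and $\phi$ are dg functors. Define $\ct=\langle\ca,\cn,\cb\rangle$ by the complexes
\begin{gather*}
\Hom_\ct(a,n)=\Hom_\cn(ia,n),\qquad \Hom_\ct(n,b)=\Hom_\cn(n,i\phi b),\\
\Hom_\ct(a,b)=\Hom_\cn(ia,i\phi b),
\end{gather*}
with composition induced from $\cn$. Since $i$ is fully faithful, $\ca$ and $\cb$ generate a copy of $\cc$ in $\ct$, with complement $\cn$. The left mutation of $b\in\cb$ through $\cn$ is $b'=\mathrm{Cone}(i\phi b\to b)$, and the formulas give $\Hom_\ct(a,b')=0$ for all $a\in\ca$. Thus also $\ct=\langle\ca\times\cb,\cn\rangle$. This proves \eqref{split}.

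Direct products of substandard categories are substandard, so the first assertion follows. Let $K$ be the commutative monoid of substandard categories modulo $\sim$, under direct product. Classes are additive by \eqref{split}. If $\ca\subset\cn$ with $\cn$ standard, then $[\ca]+[\cn/\ca]=[\cn]=0$. So $K$ is a group.
\end{proof}

We apply these adjectives to a variety or stack $Z$ when they hold for $\D(Z)$, and write $[Z]=[\D(Z)]$.

We need two statements about $\G_m$-actions. The first is a relative and equivariant form of the theorem of Halpern-Leistner and Sam \cite{HLS}. It is deduced from theirs in the appendix.

\begin{thm}\label{flop}
Let $\cw$ be a smooth GIT quotient stack with projective good moduli space $W$. Let $\lambda$ be a line bundle and $U$ a vector bundle on $\cw$, and let $\G_m$ act on the fibers of $U$ with positive weights. Assume that at every closed point $p$ of $\cw$:
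\begin{itemize}
\item the stabilizer is $\prod_j\GL(V_j)$, and it acts on $\lambda_p$ by $\prod_j(\det V_j)^{r_j}$ with all $r_j>0$;
\item the representation $T_p\cw\oplus U_p$ is a self-dual sum of trivial representations and copies of the $V_j$, $V_j^*$ and $\Hom(V_i,V_j)$, in which every $V_j$ and every $\End(V_j)$ occurs.
\end{itemize}
Let $\cy$ be the total space of $U$ and $Y$ its good moduli space. Let $Y^+,Y^-\subset\cy$ be the semistable loci of $\lambda^{\pm1}$ relative to $Y$. Then for every $\G_m$-invariant open set $O\subset Y$, with preimages $Y_O^\pm$, we have
\[
\D([Y^+_O/\G_m])\simeq\D([Y^-_O/\G_m]).
\]
\end{thm}

Here $Y$ is the relative spectrum of a nonnegatively graded algebra over $W$, with degree zero part $\co_W$. In particular $W\subset Y$ is the fixed locus. The second statement passes from a quotient to the fixed points.

\begin{lem}\label{borel}
Let $V$ be a smooth $\G_m$-variety with an equivariant projective morphism to $Y$. Let $\G_m$ act on $\A^\ell$ with weight one. Remove the preimage of $W\times\{0\}$ from $V\times\A^\ell$, and let $V_\ell$ be the quotient stack of what remains. For $\ell\gg0$, the category $\D(V_\ell)$ has a semiorthogonal decomposition with $\ell+\kappa_F$ copies of $\D(F)$ for each component $F$ of $V^{\G_m}$. Here $\kappa_F$ is the weight of $\det N_{F/V}$.
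\end{lem}

\begin{proof}
Every point $z\in V\times\A^\ell$ has a limit as $t\to0$. It has a limit as $t\to\infty$ exactly when it lies in the preimage of $W\times\{0\}$, which is projective. Choose a linearized ample line bundle. Let $w_0(z)$ and $w_\infty(z)$ be its weights at the two limits, with the sign convention $w_0\leq w_\infty$. Put $w_\infty(z)=+\infty$ if the second limit does not exist. The sets
\[
V^c=\{z\in V\times\A^\ell: w_0(z)\leq c\leq w_\infty(z)\},\qquad c\in\mathbb{R},
\]
are open. They are empty for $c\ll0$, and $[V^c/\G_m]=V_\ell$ for $c\gg0$.

They change only when $c$ is the weight of some fixed components. Then $V^{c-\epsilon}$ and $V^{c+\epsilon}$ are obtained from $V^c$ by removing, respectively, the attracting and the repelling sets of those components, which are closed in $V^c$. This is an elementary wall crossing, and the determinant of the normal bundle of $F\times\{0\}$ has weight $\ell+\kappa_F>0$. By \cite[Theorem 3.5.2]{BFK} (see also \cite[\S4]{HL}), $\D([V^{c+\epsilon}/\G_m])$ has a semiorthogonal decomposition into $\D([V^{c-\epsilon}/\G_m])$ and $\ell+\kappa_F$ copies of $\D(F)$ for each such $F$.
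\end{proof}

Next we recall stable pairs. A pair of class $\gamma=(\rho,e)$ is a bundle $E$ of rank $\rho$ and degree $e$ with a section $s$. For a real number $\tau>e/\rho$, the pair is \emph{$\tau$-semistable} if
\begin{itemize}
\item $\mu(E')\leq\tau$ for every nonzero subsheaf $E'\subset E$;
\item $\mu(E'')\geq\tau$ for every nonzero quotient bundle $E\to E''$ which kills $s$.
\end{itemize}
It is $\tau$-stable if all these inequalities are strict. Semistability forces $s\neq0$. The stack $\cp_\tau(\gamma)$ of $\tau$-semistable pairs is a GIT quotient stack with projective good moduli space \cite{KN}. (The parameter used there is $\alpha=\rho\tau-e$.) Its closed points are the pairs
\begin{equation}\label{poly}
(E,s)=(E',s)\oplus\bigoplus_j G_j\otimes V_j,
\end{equation}
where $(E',s)$ is $\tau$-stable and the $G_j$ are distinct stable bundles of slope $\tau$. The stabilizer of \eqref{poly} is $\prod_j\GL(V_j)$.

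If $\rho=1$, then $\cp_\tau(\gamma)=\sym^eX$. If $\rho\geq2$, then $\det:\cp_\tau(\gamma)\to\Pic^e X$ is smooth. Indeed, the relative obstruction space is dual to the space of maps $\psi:E\to\omega_X$ for which $s\otimes\psi$ has zero traceless part. As $s\otimes\psi$ has rank at most one, this forces $\psi=0$. Moreover, for $\rho\geq 2$ the stack is empty when $\tau>e/(\rho-1)$, as one sees from the quotient by the saturation of $s$.

Strictly semistable pairs exist for only finitely many \emph{critical} values of $\tau$. For other values the stack is a smooth projective variety $P_\tau(\gamma)$, which we call a \emph{pair space}. Write $P_{\tau\pm}(\gamma)=P_{\tau\pm\epsilon}(\gamma)$ for small $\epsilon>0$. A $\tau$-semistable pair lies in $P_{\tau-}$ exactly when it has no subsheaf of slope $\tau$. It lies in $P_{\tau+}$ exactly when no quotient bundle of slope $\tau$ kills $s$. Finally put
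\[
H(\gamma)=P_{(e/\rho)+}(\gamma).
\]
This parametrizes semistable bundles with a section which is not killed by any quotient bundle of the same slope.

To fix determinants during the induction we use the following varieties. Let $P_1,\dots,P_k$ be pair spaces whose ranks add up to $r$. Suppose that at least one of them has rank at least two, or is $\sym^nX$ with $n\geq2g-1$. For any choice of signs, the morphism
\begin{equation}\label{det}
P_1\times\dots\times P_k\longrightarrow\Pic X,\qquad (E_i,s_i)_i\longmapsto\bigotimes_i(\det E_i)^{\pm1}
\end{equation}
is then smooth. We call any of its fibers a \emph{$k$-fold product with fixed determinant}. It is smooth and projective, possibly empty.

The key step is the following wall crossing statement.

\begin{thm}\label{wall}
Let $\tau$ be a critical value for $\gamma=(\rho,e)$, where $\rho\geq2$. Let $Z_+$ and $Z_-$ be $k$-fold products with fixed determinant whose first factors are $P_{\tau+}(\gamma)$ and $P_{\tau-}(\gamma)$, and whose other data agree. Assume that all $k'$-fold products with fixed determinant with $k'>k$ are stably standard. If $Z_+$ is stably standard, then so is $Z_-$.
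\end{thm}

\begin{proof}
Let $\cw$ be the corresponding fiber of \eqref{det}, with $\cp_\tau(\gamma)$ as first factor. It is smooth and has a projective good moduli space.

\emph{Step 1: completion to a flop.} Choose an integer $B\gg0$ and put
\[
m=2\rho-2,\qquad B'=m(B+1-g)+2e.
\]
By boundedness we may assume $H^1(E(Bx))=H^1(E^*(B'x))=0$ for all $(E,s)\in\cp_\tau(\gamma)$. Let $U$ and $\lambda$ be the bundles on $\cw$ with fibers
\[
H^0(E(Bx))^{\oplus m}\oplus H^0(E^*(B'x))\qquad\text{and}\qquad\det E_x.
\]
Write $(u_1,\dots,u_m,v)$ for a vector of $U$, and view $v$ as a map $E\to\co(B'x)$. Let $\G_m$ act on $u_i$ with weight $i$ and on $v$ with weight one.

We check the hypotheses of Theorem \ref{flop} at a point \eqref{poly}. The condition on $\lambda$ holds with $r_j=\mathrm{rk}\,G_j$. The tangent space of $\cp_\tau(\gamma)$ is $\Ext^1(E/\co s,E)$. Hence, up to trivial summands, $T_p\cw$ is the sum of the representations
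\[
\Ext^1(G_j,E')\otimes V_j^*,\quad \Ext^1(E'/\co s,G_j)\otimes V_j,\quad \Ext^1(G_i,G_j)\otimes\Hom(V_i,V_j).
\]
The last multiplicity is $r_ir_j(g-1)+\delta_{ij}$, which is positive and symmetric in $i,j$. Denote the first two multiplicities by $a_j$ and $b_j$. Stability of $(E',s)$ gives $\Hom(G_j,E')=\Hom(E'/\co s,G_j)=0$. We also have $\tau\,\mathrm{rk}\,E'-\deg E'=\rho\tau-e$. By Riemann--Roch,
\[
a_j-b_j=\chi(E',G_j)-\chi(G_j,E')-\chi(G_j)=r_j\big((2\rho-1)\tau-2e+g-1\big).
\]
In $U_p$, the multiplicity of $V_j$ is positive, and it exceeds that of $V_j^*$ by
\[
mr_j(\tau+B+1-g)-r_j(-\tau+B'+1-g)=r_j\big((2\rho-1)\tau-2e+g-1\big).
\]
The two numbers agree, so $T_p\cw\oplus U_p$ is self-dual.

\emph{Step 2: the two sides.} A map $[\A^1/\G_m]\to\cy$ is given by a point of $\cy$ and a decreasing filtration $F^\bullet E$ with $s,u_i\in F^0$ and $v(F^1)=0$, such that the associated graded pair is $\tau$-semistable. The pieces $\mathrm{gr}^w$ with $w\neq0$ are then semistable of slope $\tau$. The weight of $\lambda$ is $\sum_w w\cdot\mathrm{rk}\,\mathrm{gr}^w$. So the Hilbert--Mumford criterion describes the two semistable loci as follows, after naming them suitably:
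\begin{itemize}
\item $Y^+$: no quotient bundle of $E$ of slope $\tau$ kills all of $s,u_1,\dots,u_m$;
\item $Y^-$: no subbundle of $E$ of slope $\tau$ is killed by $v$.
\end{itemize}
Let $f\neq1$ be an automorphism of $(E,s,u,v)$. The image of $f-1$ is a subsheaf killed by $v$. It is also a quotient which kills $s$ and all $u_i$. It therefore has slope $\tau$, which is excluded in both $Y^+$ and $Y^-$. Thus $Y^\pm$ have trivial stabilizers. They are smooth varieties, projective over $Y$.

\emph{Step 3: the fixed loci.} A fixed point of $Y^\pm$ carries a unique grading $E=\bigoplus E_w$ such that $s$ is a section of $E_0$, $u_i$ is a section of $E_i(Bx)$, and $v$ factors through $E_{-1}$. The pair $(E,s)$ is $\tau$-semistable exactly when $(E_0,s)$ is $\tau$-semistable and all other $E_w$ are semistable of slope $\tau$. Let $\gamma_w$ be the class of $E_w$.

A map from $E$ to a semistable bundle of slope $\tau$ kills $s$ and the $u_i$ if and only if each of its graded components does. So the point lies in $Y^+$ exactly when
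\begin{itemize}
\item $E_w=0$ for $w\notin[0,m]$ and $(E_0,s)\in P_{\tau+}(\gamma_0)$;
\item $(E_i(Bx),u_i)$ lies in the space $H$ of its class, for each $1\leq i\leq m$ with $E_i\neq0$.
\end{itemize}
Similarly, a map to $E$ is killed by $v$ if and only if its component in $E_{-1}$ is. So the point lies in $Y^-$ exactly when
\begin{itemize}
\item $E_w=0$ for $w\notin\{0,-1\}$ and $(E_0,s)\in P_{\tau-}(\gamma_0)$;
\item $(E_{-1}^*(B'x),v)$ lies in the space $H$ of its class, if $E_{-1}\neq0$.
\end{itemize}

The part of $(Y^\pm)^{\G_m}$ where $E=E_0$ is $Z_\pm$. In every other part, the first factor has been replaced by at least two pair spaces, one of which is of type $H$. By the choice of $B$, an $H$ of rank one occurring here is $\sym^nX$ with $n\geq2g-1$. Taking direct sums gives a bijective morphism from the resulting products with fixed determinant onto the fixed locus. Both are smooth, so it is an isomorphism. Hence
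\begin{equation}\label{fixed}
(Y^\pm)^{\G_m}=Z_\pm\sqcup(\text{$k'$-fold products with fixed determinant, }k'>k).
\end{equation}

\emph{Step 4: comparison.} Apply Theorem \ref{flop} to $U\oplus\co^{\oplus\ell}$, with weight one on $\co^{\oplus\ell}$, and to $O=(Y\times\A^\ell)\setminus(W\times\{0\})$. In the notation of Lemma \ref{borel}, it gives
\[
\D(Y^+_\ell)\simeq\D(Y^-_\ell).
\]
For $\ell\gg0$ the left side is stably standard, by \eqref{fixed} and Lemmas \ref{group} and \ref{borel}. Let $F$ be a component of $Z_-$. Then $\D(F)$ occurs in the right side, so $F$ is substandard. The normal bundle of $F$ in $Y^-$ is $U|_F$, so $\kappa_F=\kappa$ does not depend on $F$. All other fixed components have class zero. Therefore
\[
(\ell+\kappa)[Z_-]=0\quad\text{for all }\ell\gg0.
\]
Subtracting the relations for two consecutive values of $\ell$ gives $[Z_-]=0$.
\end{proof}

\begin{rmk}
For $r=\rho=2$ the critical values are $\tau=e-i$ with $0\leq i<e/2$. The extra fixed components in \eqref{fixed} are projective bundles over $\sym^iX$. They contribute $2(\tau+B+1-g)$ copies of $\D(\sym^iX)$ on the positive side and $-\tau+B'+1-g$ copies on the negative side. The difference is $e-3i+g-1$, the familiar number attached to the flips of Thaddeus \cite{Th1,TT}.
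\end{rmk}

\begin{thm}\label{pairs}
Every $k$-fold product with fixed determinant is stably standard. In particular, this holds for the moduli space of $\tau$-stable pairs of rank $r$ with any fixed determinant, for any noncritical $\tau$.
\end{thm}

\begin{proof}
We use descending induction on $k$. If $k=r$, all factors are symmetric powers, and one of them is a projective bundle over its component of $\Pic X$. The fiber of \eqref{det} is then a projective bundle over the product of the other $r-1$ factors, so it is standard.

If $k<r$, some factor has rank $\rho\geq2$. For $\tau>e/(\rho-1)$ this factor is empty. Decrease $\tau$ to the given value, and apply Theorem \ref{wall} at each of the finitely many critical values on the way.
\end{proof}

We can now return to bundles. For $\gcd(\rho,e)=1$, let $M(\rho,e)$ be the moduli space of stable bundles of rank $\rho$ and degree $e$, with varying determinant. The case $k=1$ of the next statement is the theorem of the introduction, and the corollary follows by taking classes in \eqref{main}.

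\begin{thm}\label{bundles}
Let $r_1+\dots+r_k=r$ and $\gcd(r_i,d_i)=1$. Every fiber $M$ of the total determinant map $\prod_i M(r_i,d_i)\to\Pic X$ is stably standard.
\end{thm}

\begin{proof}
For $n_i\gg0$, the pair space $H(r_i,d_i+n_ir_i)$ is the bundle over $M(r_i,d_i)$ with fibers $\mathbb{P}H^0(E(n_ix))$. Since a Poincar\'e bundle exists, it is the projectivization of a vector bundle of rank
\[
\chi_i=d_i+r_i(n_i+1-g).
\]
The fiber product of these projective bundles over $M$ is a $k$-fold product with fixed determinant. Its derived category has a semiorthogonal decomposition into $\prod_i\chi_i$ copies of $\D(M)$. By Theorem \ref{pairs} and Lemma \ref{group}, $M$ is substandard and
\[
\chi_1\cdots\chi_k\,[M]=0.
\]
Replacing $n_i$ by $n_i+1$ replaces $\chi_i$ by $\chi_i+r_i$, and $\gcd(\chi_i,\chi_i+r_i)=\gcd(d_i,r_i)=1$. So the factors $\chi_i$ can be removed one at a time. Thus $[M]=0$, and Lemma \ref{group} finishes the proof.
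\end{proof}

\begin{rmk}\label{mult}
Suppose $X$ is very general, so that its Hodge group is $\mathrm{Sp}_{2g}$. By additivity of noncommutative motives and their comparison with Chow motives \cite{Tab}, the decompositions \eqref{main} give
\[
H^*(Bun_r^{L,s})=\sum_j H^*(T_j)-\sum_i H^*(S_i)
\]
in the representation ring of $\mathrm{Sp}_{2g}$. This ring is freely generated by the classes $\sigma_n=H^*(\sym^nX)$ for $1\leq n<g$, together with $H^*(J)$. Indeed, these are unitriangular with respect to the classes $\Lambda^nH^1(X)$ for $n\leq g$. So the net multiplicity of every standard variety in \eqref{main} is independent of all choices.

It can be read off from del Ba\~no's formula \cite{dB}, recalled in \cite[\S2]{GL}. There every term coming from an unstable stratum has an extra factor of the Jacobian. The expansion of the zeta function in \cite[\S1]{GL} then shows that the blocks without a Jacobian factor are counted by
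\[
(\sigma_{g-1}+2\sigma_{g-2}+\dots+2\sigma_1+2)^{r-1}.
\]
For $r=2$ this is the BGMN list.
\end{rmk}

\section{Generalizations to parabolic bundles}

In the presence of a parabolic structure, the degree can be arbitrary.

\begin{thm}
Let $N$ be a moduli space of stable parabolic bundles of rank $r$ on $X$, with any fixed determinant and generic weights. Assume that the flag is complete at one of the parabolic points. Then $N$ is stably standard.
\end{thm}

\begin{proof}
We prove this for the fibers of the total determinant on $N_1\times\dots\times N_k$. Here the $N_i$ are such moduli spaces with varying determinant, and their ranks add up to $r$. Each $N_i$ is smooth over $\Pic X$, because $J$ acts on it by tensor product. We use descending induction on $k$. For $k=r$ the fiber is $J^{r-1}$.

Vary the weights of one factor along a general path. Because of the complete flag, a general point of a wall allows only one numerical splitting into two pieces. The weights of both pieces are generic there, and each piece inherits a complete flag. The spaces on the two sides of the wall have a common blow-up, along projective bundles over the product of the moduli spaces of the pieces \cite{BH}, \cite[\S7]{Th2}.

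All these spaces are smooth over $\Pic X$, so this description passes to the fibers of the total determinant. The centers are then stably standard by induction. By the blow-up formula and Lemma \ref{group}, the assertion does not depend on the generic weights.

An elementary transformation at the point with a complete flag changes the degree by one. It identifies the parabolic moduli spaces, after a shift of the weights. We may therefore assume that each $N_i$ has coprime rank and degree, and then that all weights are small. Now $N_i$ is a fiber product of flag bundles over $M(r_i,d_i)$, and Theorem \ref{bundles} applies.
\end{proof}

What remains open is the removal of the stabilization. The following is the weak form of the expectations in \cite{GL,XY}.

\begin{conj}
In \eqref{main} one can take $a=0$.
\end{conj}

\begin{rmk}
This does not follow from our theorem by a formal cancellation. Bondal and Kuznetsov \cite{Kuz2} give a category with a full exceptional collection, and an exceptional object in it whose orthogonal is nonzero and contains no exceptional object. On the other hand, our theorem shows that no invariant which is additive in semiorthogonal decompositions and vanishes on standard varieties can obstruct the conjecture.
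\end{rmk}

\appendix
\section{Windows over a good moduli space}

We prove Theorem \ref{flop} from two known results. Let $N$ be a self-dual representation of a connected reductive group $H$, whose weights span the weight space. For a cocharacter $\nu$ put
\[
\eta(\nu)=\sum_\beta\max(\langle\nu,\beta\rangle,0)-\sum_\alpha\max(\langle\nu,\alpha\rangle,0),
\]
where $\beta$ runs over the weights of $N$ and $\alpha$ over the roots. Let $\nabla$ be the polytope defined by $|\langle\nu,-\rangle|\leq\eta(\nu)/2$ for all $\nu$.

\begin{itemize}
\item[(A)] \cite[Theorem 3.2]{HLS} Let $\chi$ be a character which lies in no hyperplane spanned by weights of $N$. Let $\delta$ be a real character such that the boundary of $\delta+\nabla$ contains no integral weight. Then the bundles associated with the representations whose weights lie in $\delta+\nabla$ generate $\D([N^{ss}(\chi)/H])$.
\item[(B)] \cite[Theorem 2.10]{HL} Let a smooth quotient stack have Kempf--Ness strata with cocharacters $\nu_i$. Let $\eta_i$ be the absolute value of the $\nu_i$-weight of the determinant of the normal bundle of the $i$-th stratum. Fix a set of $\eta_i$ consecutive integers for each $i$. Then restriction to the semistable locus is fully faithful on the complexes whose $\nu_i$-weights, along the center of the $i$-th stratum, lie in these sets.
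\end{itemize}

Fix an irrational number $\varepsilon$. For a morphism $\nu:\mathrm{B}\G_m\to\cy$, let $\lambda(\nu)$ be the weight of $\nu^*\lambda$. Let $\eta(\nu)$ be the weight of the determinant of the positive weight part of the pulled back tangent complex. Let $\mathbb{M}(\cy)\subset\D(\cy)$ consist of the complexes $F$ such that, for every $\nu$, all weights of $\nu^*F$ lie in
\begin{equation}\label{window}
[\,\varepsilon\lambda(\nu)-\eta(\nu)/2,\ \varepsilon\lambda(\nu)+\eta(\nu)/2\,].
\end{equation}
This is a thick subcategory. The same definition applies to the base change $\cy_O$ along any smooth morphism $O\to Y$. We claim that both restriction functors
\begin{equation}\label{res}
\mathbb{M}(\cy_O)\longrightarrow\D(Y^\pm_O)
\end{equation}
are equivalences.

Every $\nu$ lies over a point of the good moduli space, so it lifts to any smooth cover of that space. Hence membership in $\mathbb{M}$ is local on $O$, and both sides of \eqref{res} satisfy smooth descent as dg categories. So the claim is local.

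Apply Luna's slice theorem at a closed point $p$ of $\cw$, and trivialize $U$ and $\lambda$ equivariantly on the slice. We may thus assume that
\[
\cy_O=[N/H]\times_{N/\!\!/H}O,\qquad N=T_p\cw\oplus U_p,\qquad H=\prod_j\GL(V_j),
\]
where $O$ is affine and smooth over $N/\!\!/H$, and $\lambda$ is given by the character $\lambda_p$. There is nothing to prove if $H$ is trivial.

If $\nu$ is the cocharacter of a Kempf--Ness stratum for $\lambda^{\pm1}$, then $\lambda(\nu)\neq0$, and $\eta(\nu)$ is the number $\eta_i$ in (B). The interval \eqref{window} has irrational endpoints, so it contains exactly $\eta(\nu)$ integers. By (B), the functor \eqref{res} is fully faithful.

The nonzero weights of $N$ have the form $\pm e_a$ or $e_a-e_b$, and all $\pm e_a$ occur. A hyperplane spanned by such weights has an equation $\sum_{a\in I}x_a=0$ with $I$ nonempty. All coordinates of $\lambda_p$ are positive, so $\pm\lambda_p$ lies in no such hyperplane.

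Write $N=\mathrm{Lie}(H)\oplus N'$. Then $\nabla$ is the zonotope $\frac12\sum_\beta[0,\beta]$, where $\beta$ runs over the weights of $N'$. Its facets lie in rational translates of the hyperplanes above. Hence the boundary of $\varepsilon\lambda_p+\nabla$ contains no integral weight, and (A) applies with $\delta=\varepsilon\lambda_p$ and $\chi=\pm\lambda_p$.

The bundles in (A) pull back to objects of $\mathbb{M}(\cy_O)$. Since $Y^\pm_O\to[N^{ss}(\pm\lambda_p)/H]$ is affine, they generate $\D(Y^\pm_O)$ up to direct summands. The source of \eqref{res} is idempotent complete, so \eqref{res} is essentially surjective. This proves the claim.

Finally, let $O\subset Y$ be a $\G_m$-invariant open set. Apply the claim to the terms of the \v{C}ech nerve of $O\to[O/\G_m]$. By descent, both $\D([Y^+_O/\G_m])$ and $\D([Y^-_O/\G_m])$ are equivalent to the category of complexes on $[\cy_O/\G_m]$ whose pullback lies in $\mathbb{M}(\cy_O)$. This proves Theorem \ref{flop}. \qed

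\end{document}
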